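# Adaptive Massively Parallel Constant-round Laplacian Solving

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a weighted tree, Miller and Reif's tree contraction can be read as Gaussian elimination, and Hajiaghayi, Knittel, Saleh and Su showed that tree contraction takes constantly many rounds in the Adaptive Massively Parallel Computation (AMPC) model. We extend this elimination from trees to all undirected graphs. For any constants $\epsilon,\delta>0$, we solve a Laplacian system with $n$ vertices, $m$ edges and polynomially bounded weights to error $1/\mathrm{poly}(n)$ in $O(1)$ AMPC rounds, using $O(n^\epsilon)$ memory per machine and $\widetilde O(m+n^{1+\delta})$ total memory. In the non-adaptive MPC model, our method takes $O(\log n)$ rounds with $\widetilde O(m)$ total memory, which is optimal under the 1-vs-2-Cycle conjecture. The same bounds follow for symmetric diagonally dominant systems, undirected personalized PageRank, hitting times, effective resistances and spectral partitioning.

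## 1 Introduction

This paper asks how far constant-round contraction reaches beyond trees. Miller and Reif [MR85] shrink a tree to one vertex in $O(\log n)$ parallel steps by *raking* leaves and *compressing* paths. If the tree is an electrical network, these operations remove dangling resistors and merge resistors in series. They therefore solve a linear system $Lx=b$ in the Laplacian of the tree. On general graphs this system is a central algorithmic primitive. Since the nearly linear time solver of Spielman and Teng [ST14], it has become the standard route to electrical flows, random walk statistics, sparsifiers and spectral partitions.

The *Massively Parallel Computation* (MPC) model describes systems such as MapReduce, in which small machines compute locally and communicate in rounds. With $O(n^\epsilon)$ memory per machine, the 1-vs-2-Cycle conjecture says that telling one $n$-cycle from two $n/2$-cycles takes $\Omega(\log n)$ rounds (see [GKU19]). The *adaptive* model, AMPC, avoids this barrier by letting machines query a distributed hash table during a round [BDE+19]. It admits constant-round algorithms for connectivity and minimum spanning forests [BDE+20]. Hajiaghayi, Knittel, Saleh and Su [HKSS22] pointed out that the model lacked tools that solve whole classes of problems. They supplied one for trees, namely tree contraction in $O(1/\epsilon^3)$ rounds. A Laplacian solver is such a tool for general graphs.

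Peng and Spielman [PS14] gave the first solver with nearly linear work and polylogarithmic depth. It was improved by Kyng et al. [KLP+16] and by Sachdeva and Zhao [SZ23], whose depth for error $\eta$ is $O(\log^2 n\log\log n\log(1/\eta))$. These solvers pass through a chain of $\Theta(\log n)$ graphs to gain a constant factor in accuracy. Even with constant-round sorting, they therefore need at least order $\log^2 n$ rounds for inverse polynomial error. Random walks of length $s$ can be simulated in $O(\log s)$ MPC rounds [ŁMOS20], but the memory grows with $s$, and $s$ must be of order $n^2$ already on a path. With subquadratic total memory, we know of no earlier solver that takes $o(\log n)$ AMPC rounds or $O(\log n)$ MPC rounds.

The closest work to ours is [SZ23]. It repeatedly eliminates a constant fraction of the vertices, using the random walk sampler of Durfee, Gao, Goranci and Peng [DGGP19]. We use the same sampler to shrink the graph by a polynomial factor at once.

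### 1.1 The AMPC Model

**Definition 1.** Fix a constant $0<\epsilon<1$. In the **AMPC model**, each machine has $O(n^\epsilon)$ words of memory. In one round, it makes $O(n^\epsilon)$ adaptive queries to a hash table written in the previous round, computes locally, and writes $O(n^\epsilon)$ words to the next table. In the **MPC model** there is no table, and each machine sends and receives $O(n^\epsilon)$ words per round. The **total memory** is the sum of the machines' memories.

Every MPC algorithm is also an AMPC algorithm. We use two groups of known primitives, each taking $O(1)$ rounds and nearly linear total memory.

- In MPC: sorting and prefix sums [GSZ11]. These give lookup and aggregation by key, and sparse matrix-vector products.
- In AMPC, with high probability: maximum spanning forests and connected components [BDE+20], and rooting, preorder numbers and subtree sizes of a tree [BDE+19]. With prefix sums, these give subtree sums.

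The notation $\widetilde O$ hides powers of $\log n$, and hidden constants may depend on $\epsilon$ and other fixed parameters. "W.h.p." means with probability $1-n^{-c}$ for any desired constant $c$. As in the solvers cited above, the analysis uses exact arithmetic. Remark 2 addresses word size.

### 1.2 Our Contributions

The input is a connected simple graph with $n$ vertices, $m$ edges, Laplacian $L$, and weights in $[1/W,W]$ with $W=n^{O(1)}$. We are also given a vector $b\perp\mathbf 1$. For $0<\eta\le 1/2$, an **$\eta$-solution** is a vector $x$ with
$$\|x-L^\dagger b\|_L\le\eta\,\|L^\dagger b\|_L .$$
Here $L^\dagger$ is the pseudoinverse and $\|x\|_L^2=x^\top Lx$. We assume nothing about the diameter, degrees or mixing time.

**Theorem 1.** *For all constants $\delta,c>0$, an $n^{-c}$-solution can be computed w.h.p. in $O(1)$ AMPC rounds with $O(n^\epsilon)$ memory per machine and $\widetilde O(m+n^{1+\delta})$ total memory.*

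This is one end of a tradeoff, which also covers MPC.

**Theorem 2.** *Let $2\le t\le n$ and $\ell=1+\log\log_t n$. With $O(n^\epsilon)$ memory per machine and $\widetilde O(m+nt)$ total memory, the graph can be preprocessed in $O(\ell^2)$ AMPC rounds, or in $O(\log n)$ MPC rounds, so that w.h.p. the following holds. For every $b\perp\mathbf 1$ and every $\eta$, an $\eta$-solution is computed in $O(\ell+\ell\log_t(1/\eta))$ further MPC rounds.*

Taking $t=n^\delta$ gives Theorem 1. Taking $t=\log n$ gives the nearly linear memory regime.

**Corollary 1.** *With $\widetilde O(m)$ total memory, an $\eta$-solution can be computed w.h.p. in $O((\log\log n)^2+\log(1/\eta))$ AMPC rounds, or in $O(\log n+\log(1/\eta))$ MPC rounds.*

For $n^{-O(1)}\le\eta\le1/10$, the MPC bound is optimal under the 1-vs-2-Cycle conjecture (Proposition 1). We also improve the PRAM depth of nearly linear work solvers to $O(\log n\log(n/\eta))$ (Corollary 2).

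**Remark 1.** The memory in Theorem 1 is $\widetilde O(m)$ whenever $m\ge n^{1+\Omega(1)}$. For sparser graphs, we do not obtain constant rounds and $\widetilde O(m)$ memory at the same time.

Like tree contraction, our algorithm shrinks the input in phases and then undoes them in reverse order. A phase with parameter $k$ keeps $O(m/k)$ vertices, called terminals, and eliminates the rest. It rests on three ideas.

1. A random walk can be trapped among heavy edges for a long time before it meets a terminal. We cut a maximum spanning tree into small blocks and eliminate each block exactly on one machine. This **Compress** stage removes every trap, and walks then end within $O(k^2\log n)$ steps. Preconditioning with a partitioned maximum spanning tree goes back to Vaidya (see [BGH+06]).
2. The **Rake** stage samples these walks to obtain a graph on the terminals. A second run, with pendant terminals added, gives the operators that undo the phase. Their error is polynomially small in $k$, so one pass through the phases suffices and no recursive iteration is needed.
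3. A phase needs a factor $k^{O(1)}$ of spare memory and removes all but a $1/\sqrt k$ fraction of the edges. The freed memory lets $k$ grow doubly exponentially, as in the connectivity algorithm of Andoni et al. [ASS+18].

The solver has the following consequences.

**Theorem 3.** *For inputs as specified in Section 4, each of the following can be computed w.h.p. in $O(1)$ AMPC rounds with $\widetilde O(m+n^{1+\delta})$ total memory, or in $O(\log n)$ MPC rounds with $\widetilde O(m)$ total memory:*

- *solutions of symmetric diagonally dominant systems, personalized PageRank and hitting times, to inverse polynomial error;*
- *labels that give all effective resistances within a factor $1\pm\xi$;*
- *a $(1+\xi)$-approximate second eigenvector, and a cut meeting the corresponding Cheeger bound.*

*Here $\delta,\xi>0$ are arbitrary constants.*

### 1.3 Paper Outline

Section 2 defines contractions of general graphs and the decomposition that guides them. Section 3 builds the stages of a phase (§3.1–3.3), assembles them (§3.4), and reconstructs the solution to prove Theorem 2 (§3.5). Section 4 proves Theorem 3.

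## 2 Preliminaries

Throughout, $n$ is the number of vertices of the original input and is assumed large. Intermediate graphs have size $n^{O(1)}$ and positive weights $w_e$. They may have parallel edges, and loops are discarded. The Laplacian satisfies $x^\top Lx=\sum_{e=uv}w_e(x_u-x_v)^2$, which we call the *energy* of $x$. We write $d_v$ for the weighted degree of $v$. The *volume* of a vertex set is the sum of its unweighted degrees. For symmetric matrices, $A\approx_\xi B$ means $e^{-\xi}B\preceq A\preceq e^{\xi}B$.

The *effective resistance* $R(u,v)$ is the least number such that $(x_u-x_v)^2\le R(u,v)\,x^\top Lx$ for all $x$. The resistance of a walk is $\sum 1/w_e$ over its edges, counted with multiplicity. By Cauchy–Schwarz, $q$ edge-disjoint $u$–$v$ paths, each of resistance at most $r$, give $R(u,v)\le r/q$.

**Fact 1** (matrix Chernoff bound [Tro12]). *Let $X_i$ be independent positive semidefinite random matrices of dimension $n^{O(1)}$, let $S=\sum_i\mathbb E X_i$, and let $0<\xi<1$. If always $X_i\preceq \xi^2S/(C\log n)$, for a large enough constant $C$, then $\sum_iX_i\approx_\xi S$ w.h.p.*

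**Fact 2** (resistance sampling [SS11], in the form given by Fact 1). *Suppose $\tau_e\ge w_eR(u,v)$ for each edge $e=uv$. Keep each edge independently with probability $p_e=\min(1,C\tau_e\xi^{-2}\log n)$, and give it weight $w_e/p_e$. W.h.p. the resulting Laplacian is $\approx_\xi L$.*

### 2.1 Schur Complements and Contractions

Let $G$ be connected, let $T\subseteq V$ be a nonempty set of *terminals*, and let $F=V\setminus T$. Eliminating $F$ produces three objects.

- The *Green matrix* $\Gamma$ is $L_{FF}^{-1}$, padded with zeros to a $V\times V$ matrix.
- The *harmonic extension* $Hx$ of $x\in\mathbb R^T$ is the vector of least energy that agrees with $x$ on $T$. It is $L$-orthogonal to every vector vanishing on $T$, and $H\mathbf 1=\mathbf 1$.
- The *Schur complement* is $S=\mathrm{Sc}(L,T)=H^\top LH=L_{TT}-L_{TF}L_{FF}^{-1}L_{FT}$.

It is standard that $S$ is the Laplacian of a connected graph on $T$ with the same effective resistances as $G$. The least-energy description shows that vertices can be eliminated in stages, and that elimination preserves $\approx_\xi$.

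For $b\perp\mathbf 1$ we have $b^\top L^\dagger b=\max_z(2b^\top z-z^\top Lz)$. Write $z=y+Hx$, with $y$ vanishing on $T$, and maximize over $y$ and $x$ separately. This gives
$$b^\top L^\dagger b=b^\top\Gamma b+\|H^\top b\|_{S^\dagger}^2. \tag{1}$$

**Definition 2.** An **$\alpha$-contraction** of $G$ onto $T$ consists of a graph on $T$ with Laplacian $\widehat S$, a symmetric matrix $\widehat\Gamma$, and a matrix $\widehat H$, such that
$$\widehat S\approx_\alpha S,\qquad \widehat\Gamma\approx_\alpha\Gamma,\qquad \widehat H\mathbf 1=\mathbf 1,\qquad \|(\widehat H-H)x\|_L\le\alpha\|x\|_S\ \text{ for all }x .$$

From here through §3.4, $m$ denotes an upper bound on the number of edges of the current graph. The parameter $k$ satisfies
$$\log^a n\le k\le\min(m,\,n^{\epsilon/a}) \tag{2}$$
for a sufficiently large absolute constant $a\ge2$. All exponents written $k^{O(1)}$ are independent of $a$. We may therefore assume that these quantities are at most $k^a\le n^\epsilon$.

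### 2.2 Block Decomposition

**Definition 3.** A **$k$-decomposition** of $G$ is a nonempty terminal set $T$ together with a partition of $V\setminus T$ into *blocks*. An edge joining two different blocks is *crossing*. We require the following.

1. Each block is connected, is adjacent to $T$, and has volume at most $k$.
2. For each endpoint $u$ of a crossing edge $e$, there is a path from $u$ to $T$ whose edges all weigh at least $w_e$. All its vertices except the last lie in the block of $u$.

We choose terminals by the critical vertex rule of Gazit, Miller and Teng [GMT88].

**Lemma 1.** *A $k$-decomposition with $|T|=O(m/k)$ can be found w.h.p. in $O(1)$ AMPC rounds, or in $O(\log k)$ MPC rounds, with $mk^{O(1)}$ total memory.*

*Proof.* Break ties between weights in a fixed order. We first find a rooted spanning subforest of the maximum spanning tree, with $O(m/k)$ trees and the following property.

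$(*)$ If an edge $e$ leaves a tree at $u$, then all edges on the path from $u$ to its root weigh at least $w_e$.

In AMPC, take the whole maximum spanning tree, for which $(*)$ is vacuous.

In MPC, start from singletons and perform randomized Borůvka steps. Each tree flips a coin and selects its heaviest outgoing edge. If a tails tree $Q$ selects an edge $vv'$ into a heads tree $Q'$, it joins $Q'$ along that edge and adopts the root of $Q'$. The new root path of $u\in Q$ is contained in the walk
$$u\to\mathrm{root}(Q)\to v\to v'\to\mathrm{root}(Q').$$
Any edge $e$ leaving $Q$ has $w_e\le w_{vv'}$. Applying $(*)$ to $e$ and to both ends of $vv'$ shows that $(*)$ is preserved.

While there are at least two trees, each disappears with probability $1/4$. After $O(\log k)$ steps there are at most $1+2m/k$ trees with probability at least $1/2$. We take the best of $O(\log n)$ parallel trials. The depth $h$ grows to at most $3h+1$ per step, so it stays $k^{O(1)}$. Each vertex can thus store its whole root path and update it in $O(1)$ rounds per step.

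Now let $\mathrm{vol}(v)$ be the volume in $G$ of the subtree of $v$, and put $q(v)=\lfloor\mathrm{vol}(v)/k\rfloor$. Mark $v$ if $q(v)$ is positive and exceeds $q(u)$ for every child $u$. Let $T$ consist of the marked vertices and the roots. The blocks are the components of the forest minus $T$. These steps take $O(1)$ rounds, using the tree primitives in AMPC and the stored paths in MPC.

We claim that a subtree with $q(v)\ge1$ has at most $2q(v)-1$ marks. Suppose $j$ children have positive values. These values sum to at most $q(v)$. If $j\ge2$, induction bounds the marks below $v$ by $2q(v)-2$. If $j=1$, then $v$ is marked only when its value exceeds that child's value, and induction again gives the claim. The case $j=0$ is immediate. So there are at most $4m/k$ marks in total.

Let $v$ be the top vertex of a block. Its parent is a terminal. If $q(v)=0$, the block has volume less than $k$. Otherwise, follow children of value $q(v)$ down to a marked vertex $u$. The block then has volume at most $\mathrm{vol}(v)-\mathrm{vol}(u)<k$.

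Finally, let $e=uv$ be crossing. If $u$ and $v$ lie in one tree, their tree path contains a terminal. Its edges weigh at least $w_e$, because it lies in the maximum spanning tree. If they lie in different trees, use the root path of $u$ and $(*)$. In both cases, stop the path at its first terminal. ∎

Let $L_0$ be the Laplacian of $G$ without its crossing edges.

**Lemma 2.** *If $y$ vanishes on $T$, then $\sum_{e=uv\text{ crossing}}w_e(y_u^2+y_v^2)\le k^2\,y^\top L_0y$.*

*Proof.* Let $u$ be an endpoint of $e$ in block $C$. Its path to $T$ has at most $k$ edges, each of weight at least $w_e$. By Cauchy–Schwarz, $w_ey_u^2$ is at most $k$ times the energy of $y$ on the non-crossing edges touching $C$. At most $k$ crossing edges touch $C$, and no non-crossing edge touches two blocks. Summing proves the claim. ∎

## 3 Constant-round Graph Contraction in AMPC

The core of Theorem 2 is the following guarantee for one phase, which Algorithm 1 achieves.

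**Lemma 3.** *Let $G$ be connected, with at most $m$ edges and weights between $n^{-O(1)}$ and $n^{O(1)}$, and let $k$ satisfy (2). W.h.p. one can compute an $O(k^{-1/8})$-contraction whose graph has at most $m/\sqrt k$ edges. This takes $mk^{O(1)}$ total memory and, writing $\kappa=\log_k n$, either*

- *$O(1+\log\kappa)$ AMPC rounds, or*
- *$O((1+\log\kappa)\log k+\kappa)$ MPC rounds.*

*Each of $\widehat\Gamma$, $\widehat H$ and $\widehat H^\top$ can then be applied to a vector in $O(1)$ MPC rounds within the same memory.*

> **Algorithm 1: Contract$(G,k)$**
>
> 1. Find a $k$-decomposition with terminal set $T$.
> 2. **Compress.** Subdivide each crossing edge by a midpoint. Eliminate each block exactly on one machine.
> 3. **Rake.** Eliminate the midpoints by sampling random walks to $T$.
> 4. Repeat step 3 with a pendant terminal attached to each midpoint. Use the result to record $\widehat\Gamma$ and $\widehat H$.
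> 5. **Sparsify** the graph from step 3 and return it.

We develop the two randomized stages first.

### 3.1 The Sparsify Stage

The next lemma combines known ideas. It uses spanners built by cluster contraction [BS07, BDG+21], and resistance estimates obtained from spanners of random subgraphs [KP12].

**Lemma 4.** *Let $2\le d\le n$ and $0<\xi<1$. Given a connected graph with $\nu$ vertices and $M$ edges, one can find w.h.p. a graph with $\widetilde O(\nu d/\xi^2)$ edges whose Laplacian is $\approx_\xi$ the given one. This takes $O(1+\log\log_d n)$ MPC rounds and $\widetilde O(M)$ total memory.*

*Proof.* Give edge $e$ length $1/w_e$. We first describe a routine that keeps $\widetilde O(\nu d)$ edges of any graph on $\nu$ vertices. The kept edges join the ends of each edge $e$ by a path of length at most $\sigma/w_e$, where $\sigma=O(\log^2n)$.

Initially all edges are *live*, and each vertex is the center of its own cluster. In step $j=0,1,\dots$, put $\theta_j=d^{2^j}$ and make each cluster a *leader* with probability $1/\theta_j$. In the first step with $\theta_j\ge\nu$, choose no leaders. That step is the last.

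Each non-leader orders its neighboring clusters by the shortest live edge to each. It scans this list up to and including the first leader. For each scanned cluster, it keeps that shortest edge and kills all live edges to the cluster. It then joins the leader, or disappears if it found none. Finally, edges inside the new clusters are killed. A step takes $O(1)$ rounds.

Put $h_j=(3^j-1)/2$. The following invariant holds before step $j$: each end of a live edge $e$ reaches its center by at most $h_j$ kept edges, none longer than $e$. Indeed, an edge that survives the scan of a non-leader is no shorter than the joining edge. Its end therefore reaches the new center by at most $3h_j+1=h_{j+1}$ such edges.

An edge killed in a scan is spanned by at most $4h_j+1$ kept edges, none longer than itself. An edge killed inside a cluster is spanned by at most $2h_{j+1}$ such edges. There are at most $\log_2\log n+O(1)$ steps, which gives the bound on $\sigma$.

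A center survives to step $j$ with probability at most $d/\theta_j$. So w.h.p. there are $O(\nu d/\theta_j+\log n)$ clusters, and each keeps $O(\min(\theta_j\log n,\nu))$ edges. The total is $\widetilde O(\nu d)$.

Next, consider each power of two $q\le2M$ in parallel. Color the edges independently and uniformly with $q$ colors, and run the routine on each color class, ignoring isolated vertices. Do this $\Theta(\log n)$ times in parallel. Call an edge *$q$-redundant* if it is never kept. Only $\widetilde O(q\nu d)$ edges are not $q$-redundant.

Suppose $e=uv$ has $w_eR(u,v)>2\sigma/q$, and fix the colors of all other edges. Fewer than $q/2$ colors contain a $u$–$v$ path of length at most $\sigma/w_e$ that avoids $e$, since paths of different colors are edge-disjoint. If $e$ receives any other color, it is kept. Hence w.h.p. $e$ is not $q$-redundant.

Let $q_e$ be the largest $q$ for which $e$ is $q$-redundant, and put $\tau_e=2\sigma/q_e$. If there is no such $q$, put $\tau_e=1$. W.h.p. $\tau_e\ge w_eR(u,v)$ for all edges.

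It remains to bound $\sum_e\tau_e$. Edges whose $q_e$ is the largest value tried contribute at most $2\sigma$. For any smaller $q$, the edges with $q_e=q$ are not $2q$-redundant, so they contribute $\widetilde O(\nu d)$. Edges with no $q_e$ are not $1$-redundant and also contribute $\widetilde O(\nu d)$. Thus $\sum_e\tau_e=\widetilde O(\nu d)$, and Fact 2 finishes the proof. ∎

### 3.2 The Rake Stage

**Definition 4.** A proper vertex subset $P$ of a connected graph is **$\gamma$-leaky** with respect to a diagonal matrix $\Delta$ if
$$d_v\le\Delta_{vv}\ \text{ for all }v\in P,\qquad L_{PP}\succeq\gamma\Delta .$$
We also require the diagonal entries of $\Delta$ to lie between $n^{-O(1)}$ and $n^{O(1)}$.

**Lemma 5.** *Consider a connected graph with $O(m)$ vertices and $mk^{O(1)}$ edges. Let $P$ be $1/(8k^2)$-leaky with respect to a given $\Delta$, and let $U$ be its complement. W.h.p. one can compute a graph on $U$ with Laplacian $\approx_{k^{-6}}\mathrm{Sc}(L,U)$. This takes $mk^{O(1)}$ total memory, and either $O(1)$ AMPC rounds or $O((1+\log\kappa)\log k+\kappa)$ MPC rounds.*

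*Proof for AMPC.* We recall the sampler of [DGGP19] and its analysis. For an edge $e$, run independent weighted random walks from both ends until they reach $U$. Together with $e$, they form a walk $p$ between some $u,u'\in U$. Let $r(p)$ be its resistance. Let $X_e$ be the Laplacian of one edge $uu'$ of weight $1/r(p)$, which is zero if $u=u'$. Since $R(u,u')\le r(p)$, we have $X_e\preceq\mathrm{Sc}(L,U)$.

Write $L_{PP}=D-A$ with $D$ the diagonal of degrees, and expand $L_{PP}^{-1}=\sum_{j\ge0}(D^{-1}A)^jD^{-1}$. This shows that the weight of $uu'$ in the Schur complement is $\sum_p\pi(p)$, summed over the $u$–$u'$ walks with interior in $P$. Here $\pi(p)$ is the product of the edge weights divided by the product of the interior degrees.

Let $f$ be the $i$-th edge of $p$. The sample for $f$ produces $p$, with $f$ in position $i$, with probability $\pi(p)/w_f$. Summing over $i$ and multiplying by $1/r(p)$ gives $\pi(p)$. Hence $\sum_e\mathbb EX_e=\mathrm{Sc}(L,U)$. By Fact 1, averaging $O(\xi^{-2}\log n)$ independent samples per edge gives error $\xi$ w.h.p.

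Now suppose $P$ is $\gamma$-leaky with $\gamma\ge1/(8k^2)$. Then $L_{PP}\succeq\gamma D$. The symmetric matrix $D^{-1/2}AD^{-1/2}$ has nonnegative entries, so its norm is its top eigenvalue, which is at most $1-\gamma$. Also $d_v\ge\gamma\Delta_{vv}\ge n^{-O(1)}$. A walk from $v$ therefore stays in $P$ for $s$ steps with probability
$$\big((D^{-1}A)^s\mathbf 1\big)_v\le(1-\gamma)^s\sqrt{\textstyle\sum_{z\in P}d_z/d_v}\le n^{O(1)}(1-\gamma)^s. \tag{3}$$

So w.h.p. all walks end within $O(k^2\log n)$ steps. Store prefix sums of the weights at each vertex. One step of a walk is then a binary search, and a whole walk takes $k^{O(1)}$ adaptive queries. With $\xi=k^{-6}$, all walks run in one round within $mk^{O(1)}$ total memory. ∎

### 3.3 Simulating Rake in MPC

In MPC we cannot afford one round for each step of these walks. We first shorten them by repeated squaring, in the manner of [PS14, KLP+16].

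*Proof of Lemma 5 for MPC.* All walks can advance one step in $O(1)$ rounds, by sorting their random choices together with the prefix sums.

Suppose $P$ is $(1-\rho)$-leaky with respect to $\Delta$. The matrix $N=\Delta-L_{PP}$ has nonnegative entries, so as above $\|\Delta^{-1/2}N\Delta^{-1/2}\|\le\rho$. Add a copy $\bar P$ of $P$, and form a new graph as follows.

- An edge $uv$ inside $P$ becomes $u\bar v$ and $\bar uv$, each of half the weight.
- An edge $uv$ with $u\in U$ and $v\in P$ becomes $uv$ and $u\bar v$, each of half the weight.
- Edges inside $U$ remain.
- Each $v\in P$ is joined to $\bar v$ with weight $(\Delta_{vv}-d_v)/2$, if this is positive.

The energy is convex and invariant under swapping $P$ with $\bar P$. A least-energy extension of a vector on $U$ can thus be taken equal on the two copies. On such vectors, the new energy equals the old one. So the Schur complement onto $U$ is unchanged. Every vertex still reaches $U$, so the new graph is connected.

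The block of the new Laplacian on $P\cup\bar P$ is
$$\frac12\begin{pmatrix}\Delta&-N\\-N&\Delta\end{pmatrix}.$$
Eliminating $\bar P$ leaves the block $\frac12(\Delta-N\Delta^{-1}N)$ on $P$, which lies between $(1-\rho^2)\Delta/2$ and $\Delta/2$.

The set $\bar P$ is independent, so the sampler of §3.2 eliminates it using walks of at most one step. We then apply Lemma 4 with $d=k$, which restores a fixed bound $mk^{O(1)}$ on the number of edges. Choose the combined error of these two operations to be $\zeta=k^{-7}$. In the result, $P$ is $e^{-2\zeta}(1-\rho^2)$-leaky with respect to $e^\zeta\Delta/2$. We have therefore replaced $\rho$ by at most $\rho^2+2\zeta$, in $O(1+\log\kappa)$ rounds.

Start from $\rho=1-1/(8k^2)$. While $\rho\ge1/2$, each repetition multiplies $1-\rho$ by at least $1.4$. After that, each repetition takes $\rho$ to at most $\rho/2+2\zeta$. So $O(\log k)$ repetitions give $\rho\le1/k$. Meanwhile $\Delta$ changes by a factor $k^{O(1)}$, and the accumulated error is $O(\zeta\log k)\le k^{-6}/2$.

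By (3), walks now end within $O(\kappa)$ steps w.h.p. We run the sampler once more, step by step, with error $k^{-6}/2$. ∎

### 3.4 One Contraction Phase

*Proof of Lemma 3.* Take the decomposition of Lemma 1, and put $F=V\setminus T$.

**Compress.** Replace each crossing edge $e=uv$ by two edges $uz_e$ and $z_ev$, each of weight $2w_e$. Let $P$ be the set of midpoints $z_e$, and let $L^\circ$ be the new Laplacian. Then $\mathrm{Sc}(L^\circ,V)=L$.

Distinct blocks are no longer adjacent, so $B=L^\circ_{FF}$ is block diagonal. Each block touches at most $k$ edges and can be eliminated on one machine. This gives $L'=\mathrm{Sc}(L^\circ,T\cup P)$, which has $O(mk)$ edges.

We claim that $P$ is leaky in $L'$ with respect to $\Delta=\mathrm{diag}(4w_e)$. Elimination does not increase degrees, so $z_e$ has degree at most $4w_e$. Let $y$ be any vector on $V\cup P$ that vanishes on $T$. For $e=uv$ and $z=z_e$,
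$$y_z^2\le y_u^2+(y_z-y_u)^2+y_v^2+(y_z-y_v)^2 .$$
Multiply by $4w_e$, sum over the crossing edges, and apply Lemma 2. This gives $\sum_e4w_ey_{z_e}^2\le4k^2\,y^\top L^\circ y$. Minimizing over the values of $y$ on $F$ proves the first inequality in
$$\Delta/(4k^2)\preceq L'_{PP}\preceq2\Delta . \tag{4}$$
The second holds because a Laplacian is at most twice its diagonal.

**Rake and Sparsify.** Lemma 5 approximates $\mathrm{Sc}(L',T)=S$. Apply Lemma 4 to its output, with $d=k^{1/8}$ and $\xi=k^{-1/8}$. This gives $\widehat S\approx_{O(k^{-1/8})}S$ with $\widetilde O((m/k)k^{3/8})$ edges. By (2), that is at most $m/\sqrt k$.

**The Green matrix.** Put $\mu=k^{-4}$. In the graph of $L'$, join each $z\in P$ to a new pendant terminal by an edge of weight $\mu\Delta_{zz}$. By (4), $P$ is $1/(8k^2)$-leaky there with respect to $2\Delta$. After $P$ is eliminated, the principal submatrix on the pendant terminals is
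$$Q=\mu\Delta-\mu^2\Delta(L'_{PP}+\mu\Delta)^{-1}\Delta,\qquad 0\preceq Q\preceq\mu\Delta .$$
Lemma 5 gives a sparse $\widehat Q\approx_{k^{-6}}Q$. Define
$$Y=(\mu\Delta)^{-1}-(\mu\Delta)^{-1}\widehat Q(\mu\Delta)^{-1}.$$
With $Q$ in place of $\widehat Q$, this expression equals $(L'_{PP}+\mu\Delta)^{-1}$. The difference lies between $\pm2k^{-6}(\mu\Delta)^{-1}$, and hence by (4) between $\pm4k^{-2}(L'_{PP})^{-1}$. Also by (4), $\mu\Delta\preceq4k^{-2}L'_{PP}$. Therefore $Y\approx_{O(k^{-2})}(L'_{PP})^{-1}$.

Consider the inverse of the principal submatrix of $L^\circ$ on $F\cup P$. We compute its $F\times F$ block in two ways, eliminating either $P$ or $F$ first. This gives
$$L_{FF}^{-1}=B^{-1}+J(L'_{PP})^{-1}J^\top,\qquad J=B^{-1}L^\circ_{FP}.$$
Let $\widehat\Gamma$ be $B^{-1}+JYJ^\top$, padded with zeros. Then $\widehat\Gamma\approx_{O(k^{-2})}\Gamma$.

**The harmonic extension.** Let $H_0$ be the harmonic extension from $T$ with respect to $L_0$. It is well defined because each block is connected and adjacent to $T$, and it is computed block by block. Put
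$$\widehat H=H_0-\widehat\Gamma LH_0 .$$
Since $H_0\mathbf 1=\mathbf 1$, we have $\widehat H\mathbf 1=\mathbf 1$.

Fix $x$ and let $y=H_0x-Hx$, which vanishes on $T$. The vector $H_0x$ is $L_0$-orthogonal to $y$, so
$$\|y\|_{L_0}\le\|Hx\|_{L_0}\le\|Hx\|_L=\|x\|_S.$$
Lemma 2 now gives $\|y\|_L^2\le(1+2k^2)\|x\|_S^2$. Since $LHx$ vanishes on $F$, we have $(\widehat H-H)x=y-\widehat\Gamma Ly$. Using $\widehat\Gamma\approx_{O(k^{-2})}\Gamma$, we conclude that
$$\|(\widehat H-H)x\|_L\le O(k^{-2})\|y\|_L\le O(1/k)\|x\|_S .$$

The matrices $B^{-1}$, $J$, $Y$, $H_0$ and $L$ have $mk^{O(1)}$ nonzeros. We store them separately, so applying $\widehat\Gamma$, $\widehat H$ or $\widehat H^\top$ takes $O(1)$ sparse products. The bounds on rounds and memory follow from Lemmas 1, 4 and 5. ∎

### 3.5 Reconstructing the Solution

Call a symmetric matrix $Z$ a **$\beta$-inverse** of $L$ if $b^\top Zb$ is within a factor $e^{\pm\beta}$ of $b^\top L^\dagger b$ for all $b\perp\mathbf 1$. The next lemma shows that errors only add when a phase is undone.

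**Lemma 6.** *Consider an $\alpha$-contraction with $\alpha\le1/10$. If $Z'$ is a $\beta$-inverse of $\widehat S$, then $Z=\widehat\Gamma+\widehat HZ'\widehat H^\top$ is a $(\beta+O(\alpha))$-inverse of $L$.*

*Proof.* Let $b\perp\mathbf 1$ with $b^\top L^\dagger b=1$. Both $H^\top b$ and $\widehat H^\top b$ are orthogonal to $\mathbf 1$. For every $x$,
$$b^\top(\widehat H-H)x\le\|(\widehat H-H)x\|_L\le\alpha\|x\|_S ,$$
so $\|\widehat H^\top b-H^\top b\|_{S^\dagger}\le\alpha$. By (1), $\|H^\top b\|_{S^\dagger}\le1$, and hence
$$b^\top\Gamma b+\|\widehat H^\top b\|^2_{S^\dagger}\in[1-3\alpha,\,1+3\alpha].$$
Finally, $b^\top Zb$ is within a factor $e^{\pm(\alpha+\beta)}$ of this sum. ∎

*Proof of Theorem 2.* We may assume that $t$ exceeds a large fixed power of $\log n$. Raising it that far changes the memory by only a polylogarithmic factor.

Apply Lemma 4 with $d=t^{1/8}$ and $\xi=t^{-1/8}$. This gives a graph $G_0$ with at most $m_0=n\sqrt t$ edges. For $i=0,1,\dots$, put
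$$k_i=\min(nt/m_i,\ n^\epsilon)^{1/a},\qquad m_{i+1}=m_i/\sqrt{k_i}.$$
Obtain $G_{i+1}$ by running Contract$(G_i,k_i)$ and deleting all edges lighter than $1/(Wn^5)$. Stop when at most $n^{\epsilon/2}$ edges remain, and compute the last pseudoinverse on one machine. Condition (2) holds in every phase, and each phase uses at most $m_ik_i^a\le nt$ memory.

**Number of phases.** Until $nt/m_i$ reaches $n^\epsilon$, each phase raises it to the power $1+1/(2a)$. After that, each phase divides $m_i$ by $n^{\epsilon/(2a)}$, so $O(1)$ more phases suffice. There are thus $O(\ell)$ phases. Since $k_i\ge t^{\epsilon/(2a)}$, their errors $O(k_i^{-1/8})$ sum to $t^{-\Omega(1)}$.

**Weights.** We check by induction that the Laplacian of $G_i$ is $\approx_{1/2}\mathrm{Sc}(L,V(G_i))$ and that its weights are polynomially bounded. Resistances between distinct input vertices lie in $[1/(nW),nW]$. They are preserved within a factor $2$ in the output of Contract, so no weight there exceeds $2nW$.

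That output has at most $n^2$ edges. The deleted edges therefore satisfy $\sum w_eR(u,v)\le2/n^2$, so their Laplacian is at most $2/n^2$ times the whole. Deleting them adds only $O(1/n^2)$ to the error of the phase. This completes the induction, and Lemma 3 applies in every phase.

**Rounds.** In AMPC, the initial sparsification and each phase take $O(\ell)$ rounds, for a total of $O(\ell^2)$. In MPC, put $\kappa_i=\log_{k_i}n\ge1$. Phase $i$ takes
$$O\Big(\log n\cdot\frac{1+\log\kappa_i}{\kappa_i}+\kappa_i\Big)$$
rounds. Except in the last $O(1)$ phases, the $\kappa_i$ decrease geometrically from $\kappa_0\le\log n$. Hence $\sum_i(1+\log\kappa_i)/\kappa_i=O(1)$ and $\sum_i\kappa_i=O(\log n)$. The total is $O(\log n)$.

**Solving.** Apply Lemma 6 to the phases in reverse order. This defines a $\beta$-inverse $Z$ of $L$ with $\beta=t^{-\Omega(1)}$. Applying $Z$ takes one pass down the phases and one pass up, which is $O(\ell)$ MPC rounds.

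Let $\Pi$ be the projection orthogonal to $\mathbf 1$, so that $\Pi Z\Pi\approx_\beta L^\dagger$. Starting at $x=0$, iterate
$$x\leftarrow x+\Pi Z\Pi(b-Lx).$$
Each iteration multiplies $\|x-L^\dagger b\|_L$ by at most $e^\beta-1=t^{-\Omega(1)}$. So $O(1+\log_t(1/\eta))$ iterations suffice. ∎

**Remark 2** (word size). For $\eta\ge n^{-O(1)}$, floating point words of $O(\log n)$ bits suffice. Relative errors of $n^{-C}$ in weights give spectral error $O(n^{-C})$. Rounding the sampling probabilities changes the distribution of an execution by $n^{-C+O(1)}$. The stored matrices have polynomially bounded entries, and on $\mathbf 1^\perp$ the energy and Euclidean norms of each $G_i$ agree within a factor $n^{O(1)}$. If vectors passed between phases are recentered, a rounded product thus has relative error $n^{-C+O(1)}$. Other phases barely amplify this error, because $\widehat H$ has norm at most $1+\alpha$ between the energy norms.

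**Proposition 1.** *Under the 1-vs-2-Cycle conjecture, computing a $1/10$-solution takes $\Omega(\log n)$ MPC rounds.*

*Proof.* Give the cycle edges weight $1$, and join a new vertex $g$ to every vertex with weight $n^{-3}$. Fix a cycle vertex $s$ and let $b=\mathbf 1_s-\mathbf 1_g$. With one cycle, spreading a unit flow evenly over the edges at $g$ shows $R(s,g)\le n^2+n$. With two cycles, the cycle of $s$ is separated from $g$ by a cut of weight $1/(2n^2)$, so $R(s,g)\ge2n^2$. A $1/10$-solution $x$ satisfies $|b^\top x-R(s,g)|\le R(s,g)/10$, which distinguishes the two cases. ∎

**Corollary 2.** *On a PRAM, an $\eta$-solution can be computed w.h.p. with $\widetilde O(m\log(1/\eta))$ work and $O(\log n\log(n/\eta))$ depth.*

*Proof.* Simulate the MPC algorithm with $\epsilon=1/2$ and $t=\log n$. Apart from matrix inversions, each round consists of sorting, prefix sums and entrywise operations, which have depth $O(\log n)$. A matrix of dimension $k$ can be inverted in depth $O(\log^2k)$ with $\widetilde O(k^4)$ work [Csa76]. For large $a$, this is within the budget of a phase. The last matrix has dimension $O(n^{1/4})$. Finally, $\sum_i\log^2k_i=O(\log^2n)$. ∎

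## 4 Applications

We prove Theorem 3 through one lemma per application. Each lemma holds w.h.p. within the bounds of that theorem. Each proof uses $O(1)$ MPC rounds and one parallel batch of polylogarithmically many Laplacian solves with error $n^{-O(1)}$. Graphs are as in §1.2, $D$ is the matrix of weighted degrees, and $c>0$ and $0<\xi<1$ are constants.

### 4.1 Diagonally Dominant Systems and Random Walks

**Lemma 7.** *Let $A$ be a symmetric diagonally dominant $n\times n$ matrix with $m$ nonzeros and eigenvalues in $[n^{-c},n^c]$. One can compute $A^{-1}b$ to relative Euclidean error $n^{-c}$.*

*Proof.* For a large constant $C$, add $n^{-C}I$ and delete the off-diagonal entries of magnitude below $n^{-C}$. This changes the solution by a relative error of $n^{-C+O(1)}$.

Now use Gremban's reduction [Gre96]. Create vertices $i^+$ and $i^-$ for each index, and one more vertex $g$. A negative entry $A_{ij}$ gives edges $i^+j^+$ and $i^-j^-$. A positive off-diagonal entry gives edges $i^+j^-$ and $i^-j^+$. All these edges have weight $|A_{ij}|$. Join both copies of $i$ to $g$ with weight $A_{ii}-\sum_{j\ne i}|A_{ij}|$.

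This graph is connected and has polynomially bounded weights. Its Laplacian maps $(x,-x,0)$ to $(Ax,-Ax,0)$. Solve for $(b,-b,0)$ and return half the difference of the two copies. ∎

The personalized PageRank vector with start distribution $s$ and restart probability $\alpha\ge n^{-c}$ is $\alpha D(\alpha D+(1-\alpha)L)^{-1}s$. The expected hitting times to a nonempty set with complement $F$ are $L_{FF}^{-1}(D\mathbf 1)_F$. Both are instances of Lemma 7.

### 4.2 Effective Resistances

**Lemma 8.** *One can assign a vector $\phi_v\in\mathbb R^{O(\log n)}$ to each vertex so that $\|\phi_u-\phi_v\|^2=(1\pm\xi)R(u,v)$ for all pairs $u,v$.*

*Proof.* We follow [SS11]. Let $K$ have a row $\sqrt{w_e}(\mathbf 1_u-\mathbf 1_v)^\top$ for each edge $e=uv$. Then $R(u,v)=\|KL^\dagger(\mathbf 1_u-\mathbf 1_v)\|^2$. By the Johnson–Lindenstrauss lemma, a scaled random sign matrix $\Sigma$ with $O(\log n)$ rows preserves all these squared norms within $1\pm\xi/2$ w.h.p. Each row of $\Sigma KL^\dagger$ is one solve, and its columns are the vectors $\phi_v$. Resistances are at least $1/(nW)$, so inverse polynomial solver error suffices. ∎

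### 4.3 Spectral Partitioning

Let $\mathcal N=D^{-1/2}LD^{-1/2}$. Its second smallest eigenvalue satisfies $n^{-O(1)}\le\lambda_2\le2$. The inverse power method would need $\Theta(\log n)$ consecutive solves. Our solver is accurate enough to replace them by simultaneous ones, using partial fractions.

**Lemma 9.** *One can compute a nonzero $y\perp D^{1/2}\mathbf 1$ with $y^\top\mathcal Ny\le(1+\xi)\lambda_2\|y\|^2$, and a cut of conductance at most $\sqrt{2(1+\xi)\lambda_2}$.*

*Proof.* Try $O(\log n)$ powers of two as values of $\theta$, one of which lies in $(\lambda_2/2,\lambda_2]$. For each, try $O(\log n)$ random sign vectors $g$, projected orthogonally to $D^{1/2}\mathbf 1$. By the Paley–Zygmund inequality, w.h.p. some $g$ has inner product at least $1/2$ in absolute value with a fixed unit eigenvector for $\lambda_2$. We analyze this $\theta$ and this $g$.

For $p=\Theta(\xi^{-1}\log n)$, define
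$$f(x)=\prod_{j=p+1}^{2p}\Big(1+\frac{px}{j\theta}\Big)^{-1}=\sum_{j=p+1}^{2p}c_j\Big(1+\frac{px}{j\theta}\Big)^{-1},\qquad c_j=\prod_{\substack{p<i\le 2p\\ i\ne j}}\frac{i}{i-j}.$$
Each ratio $p\lambda_2/(j\theta)$ lies in $[1/2,2]$. Hence $f(\lambda_2)\ge3^{-p}$, and $f(x)\le(1+\xi/6)^{-p}f(\lambda_2)$ whenever $x\ge(1+\xi/2)\lambda_2$. Since $\|g\|^2\le n$ and $\|\mathcal N\|\le2$, the Rayleigh quotient of $f(\mathcal N)g$ is at most
$$(1+\xi/2)\lambda_2+8n(1+\xi/6)^{-2p}\le(1+3\xi/4)\lambda_2 .$$

We evaluate $f(\mathcal N)g$ term by term. The identity $(I+s\mathcal N)^{-1}=D^{1/2}(D+sL)^{-1}D^{1/2}$ makes each term an instance of Lemma 7. Moreover,
$$|c_j|\le\frac{(2p)^{p-1}}{(j-p-1)!\,(2p-j)!}\le(4e)^p=n^{O(1)},\qquad\|f(\mathcal N)g\|\ge3^{-p}/2=n^{-O(1)}.$$
So inverse polynomial error in each term keeps the quotient at most $(1+\xi)\lambda_2$.

Project every candidate orthogonally to $D^{1/2}\mathbf 1$, and let $y$ be the nonzero one with the least quotient. By Cheeger's inequality [Chu97], some threshold cut of $D^{-1/2}y$ has conductance at most the square root of twice that quotient. Sorting and prefix sums find the best threshold cut. ∎
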